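\documentclass[a4paper,12pt]{article}
\usepackage[top=3cm,bottom=3cm,left=2.3cm,right=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{convention}{Convention}

\begin{document}

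\title{Non-uniqueness of the generator of the\\ supercritical fractional Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Energy solutions of the fractional stochastic Burgers equation on the torus exist for every dissipation exponent $\theta>1/2$, and they are known to be unique in law for $\theta\geq 3/4$. We show that this threshold is sharp. For every $\theta\in(1/2,3/4)$ and every strength of the dissipation we construct a continuum of mutually singular stationary energy solutions. All of them are exponentially ergodic Markov processes with the white noise as invariant measure, so the equation does not determine its generator. The proof is based on the zero temperature limit of the corrector of the periodic KPZ equation, which has finite energy for $\theta<3/4$ but violates the energy identity.
\end{abstract}

\section{Introduction}

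The fractional stochastic Burgers equation for $u\colon\R_+\times\T\to\R$ is
\begin{equation}\label{eq:burgers}
 \partial_t u=-\kappa A^\theta u+\partial_x u^2+\sqrt{2\kappa}\,A^{\theta/2}\xi ,
\end{equation}
where $A=-\Delta$, $\kappa>0$, and $\xi$ is a space-time white noise. Formally it preserves the law $\mu$ of the spatial white noise, on which the square has no classical meaning. In equilibrium the linear part acts on the Fourier mode $k$ at rate $|k|^{2\theta}$ and the nonlinear part at rate $|k|^{3/2}$. The equation is therefore subcritical for $\theta>3/4$, critical for $\theta=3/4$, and supercritical for $\theta<3/4$.

Energy solutions were introduced by Gon\c{c}alves and Jara~\cite{GJ14} for $\theta=1$. Gubinelli and Jara~\cite{GJ13} refined the notion by a condition on the time-reversed process. They constructed solutions for all $\theta>1/2$, which includes a part of the supercritical regime, and proved uniqueness for $\theta>5/4$. Gubinelli and Perkowski obtained uniqueness first for $\theta=1$, through the Cole--Hopf transform~\cite{GP18}, and then for $\theta\in(3/4,1]$, by constructing a domain for the infinitesimal generator~\cite{GP20}. The critical case was settled in the thesis of Gr\"afner~\cite{Gra25} and in the work of Gr\"afner, Perkowski and Popat~\cite{GPP24}. The thesis also contains Markov selection results for some supercritical equations.

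Uniqueness of supercritical energy solutions is mentioned as an open problem by Gr\"afner and Perkowski~\cite{GP24}, who prove it for a class of supercritical SDEs in finite dimensions. So scaling alone does not decide the question. In the opposite direction, convex integration gives non-uniqueness for some singular SPDEs~\cite{HZZ23}, but in a class of analytically weak solutions, without the Gaussian marginals and the two martingale properties that define an energy solution.

In this paper we answer the question for~\eqref{eq:burgers} in the whole remaining range, and the answer is negative. \emph{For all $\theta\in(1/2,3/4)$ and $\kappa>0$ there is a continuum of stationary energy solutions which are Markov processes with pairwise distinct semigroups} (Theorem~\ref{thm:main}). The martingale problem of~\cite{GP20} with cylinder functions is then ill posed for every initial density in $L^2(\mu)$. Together with the results above, this shows that for $\theta\in(1/2,1]$ uniqueness holds if and only if $\theta\geq3/4$.

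Our guide is an example of Zhikov~\cite{Zhi04} for elliptic equations with a singular divergence free drift. There, non-uniqueness comes from a function of finite energy on which the drift fails to be antisymmetric. For the Burgers drift such a function is
\[
 Y(u)=\E_W\Big[\max_{x\in\T}\big(h(x)+W(x)\big)\Big],
\]
where $h$ is the primitive of $u$ and $W$ is an independent Brownian bridge, both centered in space. It is the limit as $\nu\to0$ of the corrector $Y_\nu$ of the periodic KPZ equation with viscosity $\nu$. That corrector was found by Dunlap, Gu and Komorowski~\cite{DGK23}, see also~\cite{GK24}. They also discovered that its energy is governed by the survival of a planar Brownian motion in a wedge of angle $2\pi/3$. We use the same wedge to show that $Y$ has finite energy for~\eqref{eq:burgers} when $\theta<3/4$. The viscous dissipation of $Y_\nu$, on the other hand, tends to $\sqrt\pi/4$ and not to zero.

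Because some dissipation survives in the limit, the limit can remember the form of the viscosity. The forward dynamics dissipates in the direction of the gradient of $Y_\nu(u)$, and the time-reversed dynamics in the direction of the gradient of $Y_\nu(-u)$. We add to the vanishing viscosity a term of rank at most two which couples these directions. Cylinder functions do not see this term in the limit, but the resolvent does. For this to work, both gradients must be large at the same configurations $u$. We deduce that from a second moment bound, which rests on the theorem of Ratzkin and Treibergs~\cite{RT09} that four Brownian predators catch a Brownian prey in finite expected time.

\paragraph{Structure of the paper} Section~\ref{sec:corrector} studies the corrector. In Section~\ref{sec:resolvent} we define a one-parameter family of approximations and show that their resolvents stay apart. In Section~\ref{sec:mp} we identify their limits as Markovian energy solutions and prove the main theorem. The appendix contains the estimates for Brownian motion in cones.

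\paragraph{Notation} Let $\T=\R/\Z$ and $\hat f(k)=\int_\T e^{-2\pi\iota kx}f(x)\dd x$. We write $(f,g)$ and $|f|$ for the inner product and the norm of $L^2(\T)$, and $\langle F,G\rangle$ and $\|F\|$ for those of $L^2(\mu)$, where $\mu$ is the law of the white noise with spatial mean zero. For functions of $u$, the symbol $\E$ means integration against $\mu$. The primitive of $u$ with mean zero is $h[u]$. Under $\mu$ it is a Brownian bridge minus its average.

Let $H_m$ be the space of real trigonometric polynomials of degree at most $m$ and mean zero, $\Pi_m$ the orthogonal projection onto $H_m$, and $\mu_m$ the standard Gaussian measure on $H_m$. We regard functions on $H_m$ as functions of $\Pi_mu$. A \emph{polynomial} is a polynomial function on some $H_m$. If $F$ is smooth on $H_m$, then $DF$ is its gradient and $\nabla F:=-\partial_xDF$ is its gradient with respect to $h[u]$. For $\alpha\in\{\theta,1\}$ we set
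\[
 \LL_\alpha F=-(u,A^\alpha DF)+\tr(A^\alpha D^2F),\qquad
 \CE_\alpha(F)=\langle F,-\LL_\alpha F\rangle=\sum_{k\neq0}|2\pi k|^{2\alpha-2}\,\E|\widehat{\nabla F}(k)|^2 .
\]
The operator $-\LL_\theta$ is diagonal in the Hermite basis, with eigenvalues $\sum_i|2\pi k_i|^{2\theta}$, $k_i\neq0$. Thus it has compact resolvent and spectral gap $(2\pi)^{2\theta}$. Let $\CH^1$ be the completion of the polynomials under $\|F\|_1^2=\|F\|^2+\kappa\CE_\theta(F)$, and let $(\CH^{-1},\|\cdot\|_{-1})$ be its dual.

\begin{convention}
Unless stated otherwise, $\theta\in(1/2,3/4)$ and $\kappa>0$ are fixed, and constants hidden in $\lesssim$ may depend on them. The viscosity $\nu$ lies in $(0,1/4]$.
\end{convention}

\section{A corrector for the Burgers drift}\label{sec:corrector}

\subsection{The Poisson equation for the Galerkin approximation}

On $H_m$ the Burgers drift acts as
\[
 \GG^mF(u)=(\partial_x\Pi_mu^2,DF(u))=(u^2,\nabla F(u)).
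\]
The vector field $\partial_x\Pi_mu^2$ is even, divergence free and tangent to spheres~\cite{GJ13}. Hence $\GG^m$ is antisymmetric in $L^2(\mu_m)$, it annihilates functions of $|u|^2$, and it changes sign under conjugation with $u\mapsto-u$. Let $Q_m=|\Pi_mu|^2-2m$. Each Fourier mode contributes an eigenfunction of $\LL_\theta$ to $Q_m$, and $\sum_{k\geq1}k^{-2\theta}<\infty$. Therefore $Q_m$ converges in $\CH^{-1}$ to a limit $Q$.

For $s\in C(\T)$ define
\[
 \Phi_\nu(s)=\nu\log\int_\T e^{s(x)/\nu}\dd x,\qquad p_\nu[s]=\frac{e^{s/\nu}}{\int_\T e^{s(x)/\nu}\dd x}.
\]
Let $w\sim\mu$ be independent of $u$, let $\E_w$ be the expectation in $w$, and put $s=h[u]+h[w]$. We set
\[
 Y_{\nu,m}=\E_w\Phi_\nu(\Pi_ms),\qquad Y_\nu=\E_w\Phi_\nu(s),\qquad Y=\E_w\max s,\qquad \rho_\nu=\E_wp_\nu[s].
\]
The function $Y_{\nu,m}$ is smooth on $H_m$, its derivatives of positive order are bounded, and $\nabla Y_{\nu,m}=\E_w\Pi_mp_\nu[\Pi_ms]$. Note that $\Pi_ms$ is a conditional expectation of $s$. So $\Pi_ms\to s$ uniformly almost surely, and by the theorems of Jensen and Fernique all exponential moments of $\|\Pi_ms\|_{C^{1/3}}$ are bounded in $m$. For fixed $\nu$ this gives
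\begin{equation}\label{eq:galerkin-conv}
 \lim_{m\to\infty}\Big(\|Y_{\nu,m}-Y_\nu\|^2+\E|\nabla Y_{\nu,m}-(\rho_\nu-1)|^2\Big)=0 .
\end{equation}
In particular $Y_\nu\in\CH^1$ and $\nabla Y_\nu=\rho_\nu-1$.

The next lemma is a finite-dimensional form of the corrector equation from~\cite{DGK23,GK24}. We prove it by a direct computation.

\begin{lemma}\label{lem:poisson}
We have
\begin{equation}\label{eq:poisson}
 (\nu\LL_1+\GG^m)Y_{\nu,m}=-Q_m-\zeta_{\nu,m},
\end{equation}
where $|\langle\zeta_{\nu,m},F\rangle|\leq\varepsilon_{\nu,m}\CE_1(F)^{1/2}$ for smooth $F$ on $H_m$ with polynomially growing derivatives, and $\lim_{m\to\infty}\varepsilon_{\nu,m}=0$ for every $\nu$.
\end{lemma}

\begin{proof}
1. Let $u,w\in H_m$ and write $z=u+w$, $p=p_\nu[h[z]]$ and $q=p-1-\Pi_mp$. Let $\LL^u$ and $\LL^w$ denote $\nu\LL_1+\GG^m$ acting in $u$ and in $w$, respectively. The function $\Phi=\Phi_\nu(h[z])$ has the same derivatives in both variables, and $\LL_1F=(\partial_xu,\nabla F)+\tr\nabla^2F$. The second order terms thus cancel in
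\[
 (\LL^u-\LL^w)\Phi=\big(p-1-q,\ \nu\partial_x(u-w)+z(u-w)\big).
\]
Since $\nu\partial_xp=pz$, integration by parts shows that $p$ contributes zero. Moreover, $q$ is orthogonal to $H_m$. Hence
\[
 (\LL^u-\LL^w)\Phi=-|u|^2+|w|^2-(qz,u-w).
\]
Integrate in $w$ against $\mu_m$. As $\E_w\LL^w\Phi=0$, we get~\eqref{eq:poisson} with $\zeta_{\nu,m}=\E_w(qz,u-w)$.

2. Under $\mu_m\otimes\mu_m$ the variables $z$ and $u-w$ are independent, and $q$ is a function of $z$. Gaussian integration by parts in $u-w$ yields $\langle\zeta_{\nu,m},F\rangle=\E(DF(u),\Pi_m(qz))$. We can therefore take $\varepsilon_{\nu,m}^2=\E|A^{-1/2}\Pi_m(qz)|^2$. The function $q$ only has frequencies larger than $m$ in absolute value, so for $0<|k|\leq m$
\[
 |\widehat{qz}(k)|^2\leq|q|^2\sum_{m-|k|<|j|\leq m}|\hat z(j)|^2 .
\]
We have $|q|\lesssim m^{-1/4}\|p\|_{C^{1/3}}$, and the moments of $\|p\|_{C^{1/3}}$ are bounded in $m$. By the Cauchy--Schwarz inequality, $\varepsilon_{\nu,m}^2\lesssim_\nu m^{-1/2}\sum_{k=1}^mk^{-1}\to0$.
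\end{proof}

\subsection{A priori estimates for the corrector}

The energy of $Y_\nu$ with respect to $\LL_\theta$ stays bounded as $\nu\to0$. This is the only place where we use $\theta<3/4$.

\begin{proposition}\label{prop:energy}
We have $Y\in\CH^1$, and $Y_\nu\to Y$ in $\CH^1$ as $\nu\to0$.
\end{proposition}

\begin{proof}
Let $w_1,w_2$ be independent copies of $w$ and $s_j=h[u]+h[w_j]$. Lemma~\ref{lem:replica}, with $n=1$ and the exponents $a=1$, $b=3/2$ of Lemma~\ref{lem:cones}, gives uniformly in $\nu$
\[
 \E[\rho_\nu(0)\rho_\nu(x)]=\E\big[p_\nu[s_1](0)\,p_\nu[s_2](x)\big]\lesssim|x|^{-1/2},\qquad |x|\leq1/2 .
\]
By translation invariance, the Fourier coefficients of the left hand side are $\E|\hat\rho_\nu(k)|^2$. The Fej\'er kernel of order $2K$ is $\lesssim K\wedge(Kx^2)^{-1}$, and integrating against it we find $\sum_{|k|\leq K}\E|\hat\rho_\nu(k)|^2\lesssim K^{1/2}$. Since $\theta<3/4$, summation over dyadic blocks leads to
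\begin{equation}\label{eq:tail}
 \sup_\nu\sum_{|k|>K}|k|^{2\theta-2}\,\E|\hat\rho_\nu(k)|^2\lesssim K^{2\theta-3/2}.
\end{equation}
Almost surely $s$ has a unique maximizer, and $p_\nu[s]$ converges weakly to the Dirac mass at that point. So for each $k$ the bounded random variable $\hat\rho_\nu(k)$ converges in $L^2(\mu)$. Also $Y_\nu\to Y$ in $L^2(\mu)$, because $|\Phi_\nu(s)|\leq\|s\|_\infty$ and $\Phi_\nu(s)\to\max s$. Together with~\eqref{eq:tail} this shows that $(Y_\nu)$ is Cauchy in $\CH^1$ as $\nu\to0$.
\end{proof}

\subsection{Anomalous dissipation}

We now consider the density of the viscous dissipation,
\[
 \Gamma_\nu:=\nu|\rho_\nu|^2=\nu|\nabla Y_\nu|^2+\nu .
\]
It was shown in~\cite{DGK23} that, in our normalization, its mean is bounded away from $0$ and $\infty$. Lemma~\ref{lem:poisson} gives the limit.

\begin{lemma}\label{lem:mean}
We have $\lim_{\nu\to0}\E\Gamma_\nu=\sqrt\pi/4$.
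\end{lemma}

\begin{proof}
Testing~\eqref{eq:poisson} against $Y_{\nu,m}$, we get
\begin{equation}\label{eq:balance}
 \nu\CE_1(Y_{\nu,m})=\langle Q_m,Y_{\nu,m}\rangle+\langle\zeta_{\nu,m},Y_{\nu,m}\rangle .
\end{equation}
By Gaussian integration by parts and the symmetry between $u$ and $w$,
\[
 \langle Q_m,Y_{\nu,m}\rangle=\E(u,DY_{\nu,m})=\E(h[u],\nabla Y_{\nu,m})=\tfrac12\E\big(p_\nu[\Pi_ms],\Pi_ms\big).
\]
For $m\to\infty$ we obtain $\nu\CE_1(Y_\nu)=\frac12\E(p_\nu[s],s)$, which tends to $\frac12\E\max s$ as $\nu\to0$. Finally, $s$ has the law of $\sqrt2\,h[u]$, and the expected maximum of a standard Brownian bridge is $\sqrt{\pi/8}$.
\end{proof}

A bound on the mean does not exclude that $\Gamma_\nu(u)$ and $\Gamma_\nu(-u)$ concentrate on disjoint sets. The following result does.

\begin{proposition}\label{prop:lower}
There is $\delta>0$ such that $\mu(\Gamma_\nu\geq\delta)\geq9/10$ for all sufficiently small $\nu$.
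\end{proposition}

\begin{proof}
1. Let $\sigma\in(1,\sqrt{3/2})$ and $b>2$ be as in Lemma~\ref{lem:cones}. Let $(V_1,V_2)$ be independent of $u$ and a bridge, in the sense of the appendix, with the positive definite covariance matrix
\[
 \begin{pmatrix}2-\sigma^2&1-\sigma^2\\1-\sigma^2&2-\sigma^2\end{pmatrix}.
\]
Define
\[
 \tilde\Gamma_\nu(u)=\nu\,\E_V\big(p_\nu[\sigma h[u]+V_1],\,p_\nu[\sigma h[u]+V_2]\big)\geq0 .
\]
Consider the Ornstein--Uhlenbeck operator $UF(u)=\E_wF(\sigma^{-1}u+\sqrt{1-\sigma^{-2}}\,w)$. The two bridges $\sqrt{\sigma^2-1}\,h[w]+V_j$, $j=1,2$, are independent copies of $h[w]$. It follows that $\Gamma_\nu=U\tilde\Gamma_\nu$, and in particular $\E\tilde\Gamma_\nu=\E\Gamma_\nu$.

2. To compute $\E\tilde\Gamma_\nu^2$ we take an independent copy $(V_3,V_4)$ of $(V_1,V_2)$. The bridge $s_j=\sigma h[u]+V_j$, $j=1,\dots,4$, has the covariance matrix $C_\sigma$ of Lemma~\ref{lem:cones}. By translation invariance and Lemma~\ref{lem:replica} with $n=2$ and $a=3/2$,
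\begin{align*}
 \E\tilde\Gamma_\nu^2&=\nu^2\int_\T\E\big[p_\nu[s_1](0)\,p_\nu[s_2](0)\,p_\nu[s_3](x)\,p_\nu[s_4](x)\big]\dd x\\
 &\lesssim\int_{-1/2}^{1/2}(\nu^2+|x|)^{b-3}\dd x\lesssim1,
\end{align*}
where the last step uses $b>2$. With Lemma~\ref{lem:mean} and H\"older's inequality we conclude that $\|\tilde\Gamma_\nu\|_{L^{1-1/\sigma}(\mu)}\gtrsim1$ for small $\nu$.

3. Borell's reverse hypercontractivity~\cite{Bor82} states that $\|UF\|_{L^\beta(\mu)}\geq\|F\|_{L^\alpha(\mu)}$ for $F\geq0$, whenever $\beta<\alpha<1$ and $\sigma^{-2}\leq(1-\alpha)/(1-\beta)$. We apply it with $\alpha=1-1/\sigma$ and $\beta=1-\sigma<0$ and obtain $\E[\Gamma_\nu^{-(\sigma-1)}]\lesssim1$. The claim follows from Markov's inequality.
\end{proof}

\section{The resolvent equation}\label{sec:resolvent}

\subsection{A family of approximations}

Fix a sequence $\nu_n\to0$. By~\eqref{eq:galerkin-conv} and Lemma~\ref{lem:poisson} we can choose $m_n\geq n$ such that $Y_n^+:=Y_{\nu_n,m_n}$ satisfies
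\begin{equation}\label{eq:choice}
 \|Y^+_n-Y_{\nu_n}\|^2+\CE_1(Y_n^+-Y_{\nu_n})+\nu_n^{-1}\varepsilon_{\nu_n,m_n}^2\leq1/n .
\end{equation}
From now on we abbreviate $\nu=\nu_n$ and $m=m_n$. We set
\[
 Y_n^-(u)=Y_n^+(-u),\qquad\gamma_n^\pm=\nu|\nabla Y_n^\pm|^2,\qquad e_n^\pm=\frac{\sqrt\nu\,\nabla Y_n^\pm}{\sqrt{1+\gamma_n^\pm}} .
\]
Since $\CE_\theta\leq\CE_1$, we have $Y_n^+\to Y$ in $\CH^1$. Moreover, $\E|\gamma_n^+-\Gamma_{\nu_n}|\to0$ and $\gamma_n^-(u)=\gamma_n^+(-u)$.

Let $\chi_n\in C_c^\infty(H_m,[0,1])$ be radial with $\mu_m(\chi_n=1)\geq4/5$. For $u\in H_m$ we define a symmetric operator $\Theta_n(u)$ on $H_m$ by
\[
 \Theta_nv=\tfrac12\chi_n\big[(e_n^+,v)\,e_n^-+(e_n^-,v)\,e_n^+\big].
\]
It has norm at most one, and it is smooth and compactly supported in $u$. Write $-\dv$ for the adjoint of $\nabla$ in $L^2(\mu_m)$, so that $\dv\nabla=\LL_1$. For $|c|\leq1/2$ our approximate generator is
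\begin{equation}\label{eq:generator}
 \LL^{n,c}F=\kappa\LL_\theta F+\GG^mF+\nu\dv\big((I+c\,\Theta_n)\nabla F\big).
\end{equation}
Thus $\LL^{n,c}=\LL^{n,0}-c\,\KK_n$, where $\KK_n$ is the symmetric operator associated with the form
\[
 \KK_n(F,G)=\nu\,\E(\nabla F,\Theta_n\nabla G).
\]
For functions on $H_m$ let $\|F\|_+^2=\|F\|_1^2+\nu\CE_1(F)$, and let $\|\cdot\|_-$ be the dual norm. Both norms depend on $n$. We have $\|F\|_-\leq\|F\|_{-1}$ and $|\KK_n(F,G)|\leq\|F\|_+\|G\|_+$. The symmetric part of $-\LL^{n,c}$ has the form
\begin{equation}\label{eq:coercive}
 \CE^{n,c}(F):=\kappa\CE_\theta(F)+\nu\CE_1(F)+c\,\KK_n(F,F)\geq\kappa\CE_\theta(F)+\tfrac\nu2\CE_1(F).
\end{equation}

\begin{lemma}\label{lem:diffusion}
The operator $\LL^{n,c}$ generates a non-explosive diffusion on $H_m$ with invariant measure $\mu_m$. Let $u^{n,c}$ be its stationary version. The time reversal of $u^{n,c}$ has the generator $(\LL^{n,c})^*$ obtained from~\eqref{eq:generator} by replacing $\GG^m$ with $-\GG^m$, and $C_c^\infty(H_m)$ is a core for both generators in $L^2(\mu_m)$. The semigroup $T^{n,c}$ and the resolvent $R^{n,c}=(1-\LL^{n,c})^{-1}$ satisfy
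\begin{gather}
 \|R^{n,c}F\|_+\leq2\|F\|_-,\qquad\|(R^{n,c})^*F\|_+\leq2\|F\|_-,\label{eq:resolvent-bound}\\
 2\kappa\int_0^\infty\CE_\theta(T_t^{n,c}F)\dd t\leq\|F\|^2,\qquad
 \|T_t^{n,c}F-\E F\|\leq e^{-\kappa(2\pi)^{2\theta}t}\|F\| .\label{eq:semigroup-bound}
\end{gather}
Moreover, for $F\in L^2(\mu_m)$ with $\E F=0$,
\begin{equation}\label{eq:KV}
 \E\Big[\sup_{t\leq T}\Big|\int_0^tF(u_r^{n,c})\dd r\Big|^2\Big]\lesssim T\sup_G\frac{\langle F,G\rangle^2}{\CE^{n,c}(G)}\lesssim T\|F\|_{-1}^2,
\end{equation}
where $G$ runs through $C_c^\infty(H_m)\setminus\{0\}$ and the constants do not depend on $n$ and $c$.
\end{lemma}

\begin{proof}
The operator has smooth coefficients, and its second order coefficients are bounded and uniformly elliptic. Since $\GG^m|u|^2=0$, the function $1+|u|^2$ is a Lyapunov function, and there is no explosion. Suppose that $F\in L^2(\mu_m)$ solves $(1-\LL^{n,c})F=0$, or the adjoint equation, in the sense of distributions. Then $F$ is smooth. Test the equation against $\chi_K^2F$, where $\chi_K(u)=\chi(|u|^2/K)$ and $\chi$ is a smooth cutoff with $\chi(0)=1$. The term with $\GG^m$ drops out and we get $\|\chi_KF\|^2\lesssim_nK^{-1}\|F\|^2$, so $F=0$. Hence both operators are essentially m-dissipative on $C_c^\infty$, and their closures are adjoint to each other. This gives the statements on the invariant measure, the time reversal and the core.

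It follows that $\langle F,-\LL^{n,c}F\rangle=\CE^{n,c}(F)$ on the whole domain, and likewise for the adjoint. With~\eqref{eq:coercive} and the spectral gap we get~\eqref{eq:resolvent-bound} and~\eqref{eq:semigroup-bound}. The first bound in~\eqref{eq:KV} is the Kipnis--Varadhan inequality~\cite[Lemma~2.4]{KLO12}. The second one follows again from~\eqref{eq:coercive} and the spectral gap.
\end{proof}

Radial cutoffs also show that both domains contain all smooth functions with polynomially growing derivatives, in particular $Y_n^\pm$.

\subsection{Dependence on the parameter}

We choose the right hand sides for which we know the solution at $c=0$:
\[
 \Psi_n^+=(1-\LL^{n,0})Y_n^+,\qquad\Psi_n^-=(1-(\LL^{n,0})^*)Y_n^- .
\]
By Lemma~\ref{lem:poisson} we have $\Psi_n^+=(1-\kappa\LL_\theta)Y_n^++Q_m+\zeta_{\nu,m}$, and $\Psi_n^-(u)=\Psi_n^+(-u)$. Define two elements of $\CH^{-1}$ by
\[
 \Psi^+=(1-\kappa\LL_\theta)Y+Q,\qquad\Psi^-(u)=\Psi^+(-u).
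\]
Now $\|\zeta_{\nu,m}\|_-\leq\nu^{-1/2}\varepsilon_{\nu,m}\to0$ by~\eqref{eq:choice}, while the other terms of $\Psi_n^+$ converge in $\CH^{-1}$ by Proposition~\ref{prop:energy}. Consequently, for every polynomial $F$,
\begin{equation}\label{eq:rhs-conv}
 \limsup_{n\to\infty}\|\Psi_n^\pm-F\|_-\leq\|\Psi^\pm-F\|_{-1}.
\end{equation}
The quantity that will tell our solutions apart is
\[
 \Sigma_n(c)=\langle\Psi_n^-,R^{n,c}\Psi_n^+\rangle .
\]
It is bounded uniformly in $n$ and $c$, by~\eqref{eq:resolvent-bound} and~\eqref{eq:rhs-conv}.

\begin{proposition}\label{prop:separation}
There are $c_0\in(0,1/2]$ and $K_1,K_2>0$ such that for all large $n$ and all $-c_0\leq c<c'\leq c_0$
\[
 K_1(c'-c)\leq\Sigma_n(c)-\Sigma_n(c')\leq K_2(c'-c).
\]
\end{proposition}

\begin{proof}
1. By the definition of $\Theta_n$,
\[
 \nu(\nabla Y_n^-,\Theta_n\nabla Y_n^+)=\frac{\chi_n}2\,\frac{\gamma_n^+\gamma_n^-+\nu^2(\nabla Y_n^+,\nabla Y_n^-)^2}{\sqrt{(1+\gamma_n^+)(1+\gamma_n^-)}}
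 \geq\frac{\chi_n}2\,\frac{\gamma_n^+}{\sqrt{1+\gamma_n^+}}\,\frac{\gamma_n^-}{\sqrt{1+\gamma_n^-}} .
\]
Proposition~\ref{prop:lower} shows that for large $n$ each of the events $\{\gamma_n^+\geq\delta/2\}$, $\{\gamma_n^-\geq\delta/2\}$ and $\{\chi_n=1\}$ has probability at least $4/5$. Their intersection has probability at least $2/5$, and so
\[
 \KK_n(Y_n^-,Y_n^+)\geq K_0:=\frac{\delta^2}{20+10\delta}>0 .
\]

2. Let $\varphi=R^{n,c'}\Psi_n^+$ and $\psi=(R^{n,c})^*\Psi_n^-$. For $F\in C_c^\infty(H_m)$ we have
\[
 \langle\psi,(1-\LL^{n,c'})F\rangle=\langle\Psi_n^-,F\rangle+(c'-c)\KK_n(\psi,F).
\]
The graph norm of $\LL^{n,c'}$ controls $\|\cdot\|_+$, so by the core property we may take $F=\varphi$. This gives
\begin{equation}\label{eq:difference}
 \Sigma_n(c)-\Sigma_n(c')=(c'-c)\,\KK_n(\psi,\varphi).
\end{equation}

3. By Proposition~\ref{prop:energy} and Lemma~\ref{lem:mean}, $M:=\sup_n\|Y_n^\pm\|_+<\infty$. From the identity $(1-\LL^{n,c'})Y_n^+=\Psi_n^++c'\KK_nY_n^+$ and~\eqref{eq:resolvent-bound} we get
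\[
 \|\varphi-Y_n^+\|_+=|c'|\,\|R^{n,c'}\KK_nY_n^+\|_+\leq2c_0M,
\]
and in the same way $\|\psi-Y_n^-\|_+\leq2c_0M$. Therefore
\[
 K_0-4(c_0+c_0^2)M^2\leq\KK_n(\psi,\varphi)\leq(1+2c_0)^2M^2 .
\]
We choose $c_0$ so that the left hand side is positive, and conclude with~\eqref{eq:difference}.
\end{proof}

\section{The martingale problem}\label{sec:mp}

For $f\in C^\infty(\T)$ and $l\geq1$ let $B_l^f(u)=-((\Pi_lu)^2,\partial_xf)$. We use the notion of solution from~\cite{GJ13}.

\begin{definition}\label{def:energy}
A stationary process $u$ with paths in $C(\R_+,\CS'(\T))$ is a \emph{stationary energy solution} of~\eqref{eq:burgers} if the following holds.
\begin{enumerate}[i.]
\item The law of $u_t$ is $\mu$.
\item For every $f\in C^\infty(\T)$ the limit $\CA_t(f)=\lim_{l\to\infty}\int_0^tB_l^f(u_r)\dd r$ exists in probability, locally uniformly in $t$, and has zero quadratic variation. The process
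\[
 M_t(f)=u_t(f)-u_0(f)+\kappa\int_0^tu_r(A^\theta f)\dd r-\CA_t(f)
\]
is a continuous martingale in the filtration of $u$, with $\langle M(f)\rangle_t=2\kappa t|A^{\theta/2}f|^2$.
\item For every $T>0$ the process $(u_{T-t})_{t\in[0,T]}$ satisfies ii.\ in its own filtration, with $-B_l^f$ in place of $B_l^f$.
\end{enumerate}
\end{definition}

By the It\^o trick of~\cite{GJ13}, one obtains the same $\CA$ if $\Pi_l$ is replaced by a smooth mollifier.

\subsection{Existence of Markov solutions}

\begin{theorem}\label{thm:existence}
Let $|c|\leq1/2$. The sequence $(u^{n,c})_n$ is tight in $C(\R_+,H^{-3}(\T))$, and every limit point $u$ is a stationary energy solution and a Markov process. Let $(T_t)$ be its semigroup on $L^2(\mu)$. Along the converging subsequence we have $T_t^{n,c}F\to T_tF$ in $L^2(\mu)$ for all $t\geq0$ and all polynomials $F$.
\end{theorem}

\begin{proof}
We drop $c$ from the notation.

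1. Let $f$ be a trigonometric polynomial with mean zero, and let $n$ be so large that $f\in H_m$. By It\^o's formula,
\begin{equation}\label{eq:ito}
 u_t^n(f)=u_0^n(f)-\kappa\int_0^tu_r^n(A^\theta f)\dd r+\int_0^tB_m^f(u_r^n)\dd r+\int_0^tZ_n(u_r^n)\dd r+M_t^n,
\end{equation}
where $Z_n=-\nu\dv((I+c\,\Theta_n)\partial_xf)$ and $M^n$ is a continuous martingale with
\begin{equation}\label{eq:bracket}
 \Big|\frac{\dd}{\dd t}\langle M^n\rangle_t-2\kappa|A^{\theta/2}f|^2\Big|\leq3\nu|\partial_xf|^2 .
\end{equation}
From~\eqref{eq:coercive} we get $|\langle Z_n,G\rangle|\lesssim\sqrt\nu\,|\partial_xf|\,\CE^{n,c}(G)^{1/2}$. So~\eqref{eq:KV} gives
\begin{equation}\label{eq:viscous-drift}
 \E\Big[\sup_{t\leq T}\Big|\int_0^tZ_n(u_r^n)\dd r\Big|^2\Big]\lesssim T\nu|\partial_xf|^2\to0 .
\end{equation}

2. The polynomial $B_l^f$ lies in the second homogeneous chaos, and $\|B_l^f\|^2\lesssim l\,|\partial_xf|^2$. For $l\leq l'$ we have
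\[
 \|B_{l'}^f-B_l^f\|_{-1}^2\lesssim\sum_k|k|^2|\hat f(k)|^2\sum_{\substack{k_1+k_2=k\\|k_1|\vee|k_2|>l}}\frac1{|k_1|^{2\theta}+|k_2|^{2\theta}}\lesssim l^{1-2\theta}|\partial_xf|^2,
\]
because $\theta>1/2$. Thus, for $l\leq l'\leq m$,
\begin{equation}\label{eq:drift-cauchy}
 \E\Big[\sup_{t\leq T}\Big|\int_0^t(B_{l'}^f-B_l^f)(u_r^n)\dd r\Big|^2\Big]\lesssim T\,l^{1-2\theta}|\partial_xf|^2 .
\end{equation}
For $0<t'-t\leq1$ we split $B_{l'}^f$ at $l=l'\wedge\lceil(t'-t)^{-1/(2\theta)}\rceil$ and obtain
\begin{equation}\label{eq:drift-holder}
 \E\Big[\Big|\int_t^{t'}B_{l'}^f(u_r^n)\dd r\Big|^2\Big]\lesssim(t'-t)^{2-1/(2\theta)}|\partial_xf|^2 .
\end{equation}
The exponent is larger than one. Kolmogorov's criterion, together with~\eqref{eq:bracket} and~\eqref{eq:viscous-drift}, now shows that all terms in~\eqref{eq:ito} are tight. The same bounds give $\E\sup_{t\leq T}|\hat u_t^n(k)|^2\lesssim_T|k|^4$ uniformly in $n$ and $k$. This proves tightness in $C(\R_+,H^{-3})$.

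3. Let $u$ be a limit point. It is stationary with marginal $\mu$, and by Fatou's lemma it satisfies~\eqref{eq:drift-cauchy} and~\eqref{eq:drift-holder}. Hence $\CA(f)$ exists and obeys the bound~\eqref{eq:drift-holder}, so it has zero quadratic variation. For fixed $l$ the integral $\int_0^\cdot B_l^f(u_r)\dd r$ is a continuous functional of the path. Therefore~\eqref{eq:drift-cauchy} and~\eqref{eq:viscous-drift} imply that $(u^n,M^n)$ converges in law to $(u,M(f))$. By~\eqref{eq:bracket} the martingales $M^n$ are bounded in $L^4$ on compact time intervals. It follows that $M(f)$ and $M_t(f)^2-2\kappa t|A^{\theta/2}f|^2$ are martingales in the filtration of $u$. All estimates are continuous in $f\in H^2(\T)$, so ii.\ extends to all smooth $f$. By Lemma~\ref{lem:diffusion} the same argument applies to the reversed processes, which gives iii.

4. Define the contractions $T_tF=\E[F(u_t)\,|\,u_0]$ on $L^2(\mu)$. We extend $T_t^n$ to a contraction on $L^2(\mu)$ by first conditioning on $\Pi_mu$. Let $F$ be a bounded continuous function of finitely many Fourier modes. Convergence in law implies that $T_t^nF\to T_tF$ weakly in $L^2(\mu)$ for every $t$. The spectral projection $P_K$ of $-\LL_\theta$ onto $[0,K]$ has finite rank, and by~\eqref{eq:semigroup-bound}
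\[
 \sup_n\int_0^\infty\|(1-P_K)T_t^nF\|^2\dd t\lesssim K^{-1}\|F\|^2 .
\]
Hence $T^nF\to TF$ strongly in $L^2([0,T],L^2(\mu))$. The maps $t\mapsto T_t^nF$ are equicontinuous, by tightness and because $\|T_t^nF-T_{t'}^nF\|^2\leq\E|F(u_t^n)-F(u_{t'}^n)|^2$. So $T_t^nF\to T_tF$ strongly for every $t$, and by density this holds for all $F\in L^2(\mu)$.

Finally, let $F_0,\dots,F_j$ be bounded continuous functions of finitely many modes and let $t_0<\dots<t_j$. The Markov property of $u^n$ and the strong convergence give
\[
 \E\Big[\prod_{i=0}^jF_i(u_{t_i})\Big]=\big\langle F_0,T_{t_1-t_0}\big(F_1T_{t_2-t_1}(F_2\cdots T_{t_j-t_{j-1}}F_j)\big)\big\rangle .
\]
Thus $u$ is a Markov process with semigroup $(T_t)$.
\end{proof}

\begin{lemma}\label{lem:identify}
In the setting of Theorem~\ref{thm:existence}, the resolvent $R=\int_0^\infty e^{-t}T_t\dd t$ extends to a bounded operator from $\CH^{-1}$ to $\CH^1$. Along the converging subsequence, $\Sigma_n(c)\to\langle\Psi^-,R\Psi^+\rangle$.
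\end{lemma}

\begin{proof}
For polynomials $F^\pm$ we have $\langle F^-,R^{n,c}F^+\rangle\to\langle F^-,RF^+\rangle$. By~\eqref{eq:resolvent-bound} the limit is at most $2\|F^-\|_{-1}\|F^+\|_{-1}$, which gives the extension. From~\eqref{eq:resolvent-bound} and~\eqref{eq:rhs-conv} we get
\[
 \limsup_n|\Sigma_n(c)-\langle F^-,RF^+\rangle|\leq2\|\Psi^--F^-\|_{-1}\|\Psi^+\|_{-1}+2\|F^-\|_{-1}\|\Psi^+-F^+\|_{-1}.
\]
Now let $F^\pm\to\Psi^\pm$ in $\CH^{-1}$.
\end{proof}

\subsection{Non-uniqueness of solutions}

\begin{theorem}\label{thm:main}
Let $\theta\in(1/2,3/4)$ and $\kappa>0$. There are $c_0>0$ and stationary energy solutions $u^c$ of~\eqref{eq:burgers}, $c\in[-c_0,c_0]$, whose laws $\P^c$ have the following properties.
\begin{enumerate}[i.]
\item Each $u^c$ is a Markov process, and its semigroup satisfies
\[
 \|T_t^cF-\E F\|\leq e^{-\kappa(2\pi)^{2\theta}t}\|F\|,\qquad F\in L^2(\mu).
\]
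\item The semigroups $T^c$ are pairwise distinct, and the laws $\P^c$ are mutually singular.
\item For every probability density $\eta\in L^2(\mu)$ the laws $\eta(u_0)\P^c$ are pairwise distinct. Each of them solves the cylinder function martingale problem of~\cite{GP20} for~\eqref{eq:burgers}, with initial distribution $\eta\,\dd\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c_0$ be as in Proposition~\ref{prop:separation}. For large $n$ the functions $\Sigma_n$ are uniformly bounded and uniformly Lipschitz on $[-c_0,c_0]$. Along a subsequence they converge uniformly to a function $\Sigma$, which is strictly decreasing by the same proposition. For each $c$ we pass to a further subsequence along which $u^{n,c}$ converges in law, and call the limit $u^c$. By Theorem~\ref{thm:existence} it is a stationary energy solution and a Markov process, and the bound in i.\ is inherited from~\eqref{eq:semigroup-bound}.

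By Lemma~\ref{lem:identify}, the resolvent $R^c$ of $T^c$ satisfies $\langle\Psi^-,R^c\Psi^+\rangle=\Sigma(c)$. The elements $\Psi^\pm$ do not depend on $c$ and $\Sigma$ is injective, so the semigroups are distinct. By i.\ each $\P^c$ is ergodic under time shifts, and distinct ergodic measures are mutually singular. This proves ii.

Under $\eta(u_0)\P^c$ the shifted path $(u_{t+r})_{r\geq0}$ has the law $((T_t^c)^*\eta)(u_0)\P^c$. By i.\ this converges to $\P^c$ in total variation as $t\to\infty$. So the laws in iii.\ are distinct. The cylinder function martingale problem has three requirements: the bound $\E|F(u_t)|\lesssim\|F\|$, the martingale property in Definition~\ref{def:energy}.ii, and the It\^o trick. The first follows from the Cauchy--Schwarz inequality. The second is preserved by a change of measure that depends only on $u_0$. The third holds under $\P^c$ for all moments by~\cite[Lemma~2]{GJ13} and hypercontractivity, and it passes to $\eta(u_0)\P^c$ by the Cauchy--Schwarz inequality, in the form required in~\cite{GP20}.
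\end{proof}

\begin{corollary}
Let $\theta\in(1/2,1]$ and $\kappa>0$. Stationary energy solutions of~\eqref{eq:burgers} are unique in law if and only if $\theta\geq3/4$. The same is true within the class of Markov processes.
\end{corollary}

\begin{proof}
Uniqueness in law is due to~\cite{GP20} for $\theta>3/4$ and to~\cite{Gra25,GPP24} for $\theta=3/4$. The converse is Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
For the plain vanishing viscosity limit $c=0$ the energy identity fails by an explicit amount. Indeed $R^{n,0}\Psi_n^+=Y_n^+$, so the proof of Lemma~\ref{lem:identify} gives $R^0\Psi^+=Y$. By~\eqref{eq:balance}, \eqref{eq:choice} and Lemma~\ref{lem:mean},
\[
 \langle\Psi^+,R^0\Psi^+\rangle-\|R^0\Psi^+\|_1^2=\langle Q,Y\rangle=\frac{\sqrt\pi}4 .
\]
\end{remark}

\begin{remark}
The operator $\Theta_n$ is non-local in space. Our result does not decide whether local approximations, such as the vanishing viscosity or particle systems, converge to one and the same solution. It shows that such a convergence cannot be deduced from Definition~\ref{def:energy} alone, even together with the Markov property. We make no claim for $\theta\leq1/2$, where the It\^o trick no longer defines the nonlinearity.
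\end{remark}

\appendix
\section{Auxiliary results}

Let $C$ be a positive definite $N\times N$ matrix. A \emph{bridge with covariance $C$} is a process of the form $C^{1/2}(h[w_1],\dots,h[w_N])$ with independent $w_j\sim\mu$. Let $S$ be a Brownian motion in $\R^N$ with covariance $C$ and $S(0)=0$. We call $a>0$ \emph{admissible} for $C$ if
\begin{equation}\label{eq:admissible}
 \P\Big(\max_j\sup_{t\leq T}S_j(t)\leq r\Big)\lesssim r^aT^{-a/2},\qquad r,T>0 .
\end{equation}
By scaling it suffices to check this for $r=1$ and large $T$.

\begin{lemma}\label{lem:cones}
Let
\[
 C=\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad
 C_\sigma=\begin{pmatrix}2&1&\sigma^2&\sigma^2\\1&2&\sigma^2&\sigma^2\\\sigma^2&\sigma^2&2&1\\\sigma^2&\sigma^2&1&2\end{pmatrix}.
\]
The exponent $1$ is admissible when $N=1$, and $3/2$ is admissible for $C$. There are $\sigma\in(1,\sqrt{3/2})$ and $b>2$ such that $b$ is admissible for $C_\sigma$.
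\end{lemma}

\begin{proof}
For $N=1$ use the reflection principle. For $N\geq2$, a linear change of variables turns the event in~\eqref{eq:admissible} into the survival of a standard Brownian motion in a convex polyhedral cone. By~\cite{DeB87,BS97} its probability for $r=1$ is asymptotic to a positive multiple of $T^{-a/2}$. Here $a>0$ solves $a(a+N-2)=\lambda_1$, and $\lambda_1$ is the first Dirichlet eigenvalue of the intersection of the cone with the unit sphere. For $C$ the cone is a wedge of angle $2\pi/3$, so $a=3/2$.

For $C_1$ we can write $S_j=\beta_j-\beta_0$ with independent standard Brownian motions $\beta_0,\dots,\beta_4$. Theorem~1 of~\cite{RT09} states that the first time at which one of $\beta_1,\dots,\beta_4$ meets $1+\beta_0$ has finite expectation. This means $a>2$. The cone for $C_\sigma$ is the image of the cone for $C_1$ under a linear map that tends to the identity as $\sigma\to1$. The induced diffeomorphism of the sphere tends to the identity in $C^1$, so the variational formula shows that $\lambda_1$ is continuous at $\sigma=1$. Hence $a>2$ also for $\sigma>1$ close to $1$.
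\end{proof}

Next we pass from the hard constraint in~\eqref{eq:admissible} to exponential weights, without any logarithmic loss. A different stopping time argument serves this purpose in~\cite{DGK23} for the wedge. Let
\[
 I_j(T)=\int_0^Te^{S_j(t)}\dd t,\qquad I(T)=\max_jI_j(T),\qquad\omega_T=\prod_{j=1}^NI_j(T)^{-1/2}.
\]

\begin{lemma}\label{lem:soft}
Let $a$ be admissible for $C$. For $T\geq1$ and $z\geq0$ we have
\begin{equation}\label{eq:soft}
 \E\big[1\wedge(e^z/I(T))^{1/2}\big]\lesssim(1+z)^aT^{-a/2},\qquad\E[\omega_T]\lesssim T^{-a/2}.
\end{equation}
If $S$ consists of some of the coordinates of a Brownian motion $\bar S$ started at $0$, and if $k>a\vee1$, then
\begin{equation}\label{eq:soft-moment}
 \E\Big[\omega_T\sup_{t\leq T}|\bar S(t)|^k\Big]\lesssim T^{(k-a)/2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $I_j(T)\geq e^{-X}$, where $X=\max_j\sup_{t\leq1}|S_j(t)|$ has Gaussian tails. So we may assume $T\geq4$.

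1. For $i\geq0$ let $\tau_i$ be the first time at which $\max_jS_j=i$. The events $E_i=\{\tau_i\leq T-1<\tau_{i+1}\}$ form a partition. Fix $i$, and cut the interval $[\tau_i,\tau_i+1]$ out of the path. That is, let
\[
 \beta(t)=S(\tau_i+t)-S(\tau_i),\quad t\in[0,1],\qquad
 \tilde S(t)=\begin{cases}S(t),&t\leq\tau_i,\\S(t+1)-\beta(1),&t>\tau_i.\end{cases}
\]
By the strong Markov property, $\tilde S$ has the law of $S$ and is independent of $\beta$. Let $X_i=\max_j\sup_{t\leq1}|\beta_j(t)|$. On $E_i$ we have $I(T)\geq e^{i-X_i}$ and $\max_j\sup_{t\leq T-2}\tilde S_j(t)\leq i+1+X_i$. Conditioning on $\beta$ and using~\eqref{eq:admissible}, we get
\begin{equation}\label{eq:level}
 \E[I(T)^{-1/2};E_i]\lesssim e^{-i/2}\,\E\big[e^{X_i/2}(i+1+X_i)^a\big]T^{-a/2}\lesssim e^{-i/2}(1+i)^aT^{-a/2}.
\end{equation}
We multiply by $e^{z/2}$ and sum over $i\geq\lceil z\rceil$. Adding $\P(\tau_{\lceil z\rceil}>T-1)\lesssim(1+z)^aT^{-a/2}$ gives the first bound in~\eqref{eq:soft}.

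2. Summing~\eqref{eq:level} over all $i$ yields $\E[I(T)^{-1/2}]\lesssim T^{-a/2}$. Let $I'$ be defined like $I$, but for $S(1+\cdot)-S(1)$. It is independent of $X$. Since $I(T)\geq e^{-X}I'(T-1)$ and $I_j(T)\geq e^{-X}$ for all $j$, we have $\omega_T\leq e^{NX/2}I'(T-1)^{-1/2}$. This gives the second bound in~\eqref{eq:soft}.

3. Let $O_i=\sup_{t\in[2^i,2^{i+1}]}|\bar S(t)-\bar S(2^i)|$. If $1\leq2^i\leq T$, then $\omega_T\leq\omega_{2^i}$, and $\omega_{2^i}$ is independent of $O_i$. Hence $\E[\omega_TO_i^k]\lesssim2^{i(k-a)/2}$. Also $\E[\omega_T\sup_{t\leq1}|\bar S(t)|^k]\lesssim1$. As $k>a$, Minkowski's inequality in $L^k(\omega_T\dd\P)$ leads to a geometric sum dominated by its last term, and~\eqref{eq:soft-moment} follows.
\end{proof}

\begin{lemma}\label{lem:replica}
Let $(s_1,\dots,s_{2n})$ be a bridge with covariance $C$. Suppose that $a\geq1$ is admissible for both diagonal $n\times n$ blocks of $C$, and that $b\geq a$ is admissible for $C$. Then, uniformly in $\nu\in(0,1/4]$ and $|x|\leq1/2$,
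\[
 \E\Big[\prod_{j\leq n}p_\nu[s_j](0)\prod_{j>n}p_\nu[s_j](x)\Big]\lesssim\nu^{4a-4n}(\nu^2+|x|)^{b-2a}.
\]
\end{lemma}

\begin{proof}
1. By reflection we may assume $x\geq0$. Let $L=\nu^{-2}\geq16$ and $d=Lx$, and consider $\tilde s(y)=s(\nu^2y)/\nu$ on $\R/L\Z$. Put $y_j=0$ for $j\leq n$ and $y_j=d$ for $j>n$. The left hand side equals $L^{2n}\E\prod_jZ_j^{-1}$, where
\[
 Z_j=\int_0^Le^{\tilde s_j(y)-\tilde s_j(y_j)}\dd y .
\]
Let $r=1\vee(d/4)$, $J=[-r,d+r]$ and $T=L/16$. Let $Z_j^{\mathrm{loc}}$ be the part of $Z_j$ that comes from $[y_j-r,y_j+r]$. Let $O$ be the largest oscillation of the $\tilde s_j$ on $J$, and put $z=2O+\log(2r)$. Let $I_j^\pm(T)$ and $I^\pm(T)$ be the integrals of Lemma~\ref{lem:soft} for the increments of $\tilde s$ going outwards from the two endpoints of $J$. Then $Z_j^{\mathrm{loc}}\leq2re^O$ and $Z_j\geq e^{-O}I_j^\pm(T)$. Since also $Z_j^{\mathrm{loc}}\leq Z_j$, the product $\prod_jZ_j^{\mathrm{loc}}/Z_j$ is at most $1\wedge(e^z/I^\pm(T))$ for both signs. Thus
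\begin{equation}\label{eq:factorize}
 \prod_jZ_j^{-1}\leq\prod_j(Z_j^{\mathrm{loc}})^{-1}\prod_\pm\Big(1\wedge\big(e^z/I^\pm(T)\big)^{1/2}\Big).
\end{equation}

2. The right hand side of~\eqref{eq:factorize} only involves the increments of $\tilde s$ on an arc of length at most $7L/8$. Their law has a density bounded by $8^n$ with respect to the law of a Brownian motion with covariance $C$, so we may replace $\tilde s$ by this Brownian motion. Conditioning on the increments in $J$ and applying~\eqref{eq:soft} on both sides, we find
\[
 \E\prod_jZ_j^{-1}\lesssim L^{-b}\,\E\Big[(1+z)^{2b}\prod_j(Z_j^{\mathrm{loc}})^{-1}\Big].
\]

3. We claim that the last expectation is $\lesssim r^{b-2a}$. If $d<4$, then $r=1$, $Z_j^{\mathrm{loc}}\geq e^{-O}$, and $O$ has Gaussian tails, so this is clear. Let $d\geq4$. We bound $Z_j^{\mathrm{loc}}$ from below by the geometric mean of its left and right halves. Then $\prod_j(Z_j^{\mathrm{loc}})^{-1}$ is at most a product of four independent weights of the form $\omega_r$. They belong to the intervals $[-r,0]$, $[0,r]$, $[d-r,d]$, $[d,d+r]$, and to the first or the second diagonal block of $C$. Each has expectation $\lesssim r^{-a/2}$.

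The oscillation $O$ is at most the sum of the oscillations on these four intervals and on $[r,d-r]$, which has length $2r$. For the four intervals we apply~\eqref{eq:soft-moment} with $k=2b$, and the fifth oscillation is independent of the weights. In each case the $2b$-th power of the oscillation costs a factor $r^b$. Since also $(1+\log(2r))^{2b}\lesssim r^b$, the claim follows.

Altogether the expectation in the lemma is $\lesssim L^{2n-b}r^{b-2a}$, and $r$ is comparable to $1+d=L(\nu^2+x)$.
\end{proof}

\end{document}
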